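# How Well Can Add-on Products Be Priced? Sharp Limits for Hierarchies, Two-Way Discounts and Space Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how accurately a retailer can price products that are sold as add-ons to one another. Simchi-Levi, Sun and Zhang gave an FPTAS for one layer of add-ons, with one-way discounts and add-on demand that is the same for every core product. We determine what is achievable when each restriction is removed. With many layers of add-ons, pricing becomes the tollbooth problem on trees. We prove that this problem has no constant-factor approximation unless P = NP. Under the Exponential Time Hypothesis (ETH), the known ratio $\Omega(\log\log N/\log N)$ for $N$ products is optimal up to a factor $O((\log\log N)^2)$. For two-way discounts, the optimal ratio is $1/4$ unless P = NP. For one-way discounts with core-dependent demand, it is $1/2$ under ETH. The last proof also shows that $1/2$ is optimal for cardinality-constrained assortment planning under the Markov chain model and under customized multinomial logit demand. The two discount thresholds persist when demand must be learned online.

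**Key words:** revenue management, add-on discount, tollbooth pricing, assortment planning, hardness of approximation

## 1. Introduction

Many products are bought only together with something else. A console leads to a game, and the game leads to an expansion. Lowering one price therefore creates revenue elsewhere, and a retailer must decide which products should earn a margin and which should attract customers.

Simchi-Levi, Sun and Zhang (2020) formalized this decision for core and supportive products. They gave an FPTAS and used it as the subroutine of a learning algorithm. Their method works because the core products affect the supportive products through a single number, the total core demand.

Three common features break this structure. Add-ons can have add-ons of their own. Discounts can run in both directions, which those authors pose as their first open direction. Finally, different core products can lead to different add-on purchases. A simple algorithm with a weak guarantee is available in each case. The question is whether a substantially better one exists.

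**Our Contributions.** We show that, in the worst case, none does. A $\rho$-approximation is a polynomial-time algorithm that always earns at least $\rho$ times the optimal revenue.

- **Hierarchies (Theorem 2, the main result).** The tollbooth problem on trees has no constant-factor approximation unless P = NP. Under ETH, its best ratio lies between $\Omega(\log\log N/\log N)$ and $O((\log\log N)^3/\log N)$. To our knowledge, no superconstant hardness was known for this problem, which dates from 2005.
- **Two-way discounts (Theorem 3).** The ratio $1/4$ is achievable, and $1/4+\varepsilon$ is NP-hard. The proof also gives tight NP-hardness for graph pricing without using the Unique Games Conjecture.
- **Space constraints (Theorem 4).** Under ETH, $1/2$ is the optimal ratio for one-way discounts. It is also optimal for two standard assortment problems, which closes the gaps left by Désir et al. (2020), El Housni and Topaloglu (2023) and Udwani (2025).
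- **Learning (Theorem 5).** Both discount thresholds can be attained online with $\tilde O(\sqrt T)$ regret, and no efficient learner can exceed them.

The lower bounds are the new part of the paper. The matching algorithms use standard ideas.

### 1.1. Literature Review

**Pricing complementary products.** Guruswami et al. (2005) introduced the tollbooth problem, proved it APX-hard, and solved the case in which all customer paths start at the root. Elbassioni et al. (2009) obtained the ratio $\Omega(1/\log N)$, which Gamzu and Segev (2010) improved to $\Omega(\log\log N/\log N)$. Grandoni and Rothvoß (2016) gave a PTAS when the tree is a path.

Graph pricing is the special case of a star. Balcan and Blum (2007) gave a $1/4$-approximation for it. Under the Unique Games Conjecture, Khandekar et al. (2009) ruled out $1/2+\varepsilon$ and Lee (2015) ruled out $1/4+\varepsilon$. We borrow Lee's directed-cut formulation and his geometrically spaced budgets. Our gadget adapts the partition systems of Feige (1998).

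**Assortment planning.** For the Markov chain model of Blanchet et al. (2016) with a cardinality constraint, Désir et al. (2020) gave a $(1/2-\varepsilon)$-approximation and proved APX-hardness. For customized multinomial logit (MNL) demand, El Housni and Topaloglu (2023) ruled out $1-1/e+\varepsilon$, and Udwani (2025) gave a $(1/2-\varepsilon)$-approximation. Udwani also showed that $1/2$ is tight for an abstract class of functions accessed by value queries. That result does not cover these explicit models.

Our reduction uses birthday repetition (Aaronson et al. 2014), as applied to dense subgraphs by Braverman et al. (2017) and Manurangsi (2017). We combine it with the blowing-up method of Ahlswede et al. (1976) and the leftover hash argument of Impagliazzo et al. (1989).

**Learning with an optimization subroutine.** Wang et al. (2022) learn the prices of a focal and an ancillary product. Wang and Chen (2017) and Hu and Ghuge (2026) convert offline approximation algorithms into learning algorithms. Our results identify the best subroutine that such conversions can be given.

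**Organization of the paper.** Section 2 defines the models and Section 3 gives the optimization subroutine. Section 4 treats hierarchies and two-way discounts, and Section 5 treats space constraints. Section 6 covers learning. Section 7 discusses the assumptions, and Section 8 concludes.

## 2. Model

Prices are nonnegative margins, so a price of zero means selling at cost. All input numbers are rational.

**Add-on discounts.** There are $N$ products. For product $j$ the retailer chooses an option $o_j=(p_j,e_j)$. The regular price $p_j$ comes from a given finite set. The add-on price $e_j$ either equals $p_j$ or is a smaller member of a given finite set of discount prices. At most $S$ products may have $e_j<p_j$.

In each period, product $i$ makes a primary sale with probability $\alpha_i(p_i)$. Its buyer then adds product $j$ with probability $\beta_{ij}(o_j)$. The expected revenue is

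$$\mathcal R(o)=\sum_i\alpha_i(p_i)\Big(p_i+\sum_{j\ne i}\beta_{ij}(o_j)\,e_j\Big),$$

and $\mathcal R^*$ denotes its maximum. This is the *two-way* problem. In the *one-way* problem, the products are split into core and supportive products, and $\beta_{ij}=0$ unless $i$ is core and $j$ is supportive. The model of Simchi-Levi et al. (2020) is the one-way case in which $\beta_{ij}$ is the same for every core product $i$.

**Hierarchies.** In the *tollbooth problem*, the $N$ products are the edges of a tree, and the retailer assigns each a nonnegative price. Each customer has a path and a budget. She pays the total price of her path if it is within her budget, and otherwise pays nothing.

In retail terms, the edges above a product are its prerequisites. A customer wants two products, already owns their common prerequisites, and must buy the rest. In *graph pricing*, there is no tree and each customer wants an arbitrary pair of products.

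**Substitution.** In the two assortment problems, prices are fixed and the retailer carries at most $S$ products.

- Under the *Markov chain model*, a customer starts at a random product and buys it if it is carried. Otherwise she moves to another product or leaves, according to given transition probabilities.
- Under *customized MNL*, a customer has a random type $j$ and is shown a type-specific subset $Y$ of the carried products. She buys $i\in Y$ with probability $w_{ji}/(1+\sum_{i'\in Y}w_{ji'})$.

We use ETH in the form that 3SAT with $n$ clauses cannot be decided in time $2^{o(n)}$ (Impagliazzo et al. 2001).

## 3. Optimization Subroutine

The subroutine designates some products as loss leaders and optimizes the others. Its randomized form goes back to Balcan and Blum (2007).

**Algorithm 1.** For each candidate set $L$, do the following.

1. Give each $i\in L$ no discount and a price that maximizes $\alpha_i$. Call this maximum $\bar\alpha_i$.
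2. For $j\notin L$, let $G_j^L(o_j)=\alpha_j(p_j)p_j+e_j\sum_{i\in L}\bar\alpha_i\beta_{ij}(o_j)$.
3. Maximize $\sum_{j\notin L}G_j^L(o_j)$ by giving discounts to the at most $S$ products with the largest positive gains from a discount.

Return the best solution found. For the one-way problem, the candidates are the empty set and the set of core products. For the two-way problem, give the products distinct nonzero binary vectors of length $\lceil\log_2(N+1)\rceil$. For each binary vector $b$ of that length, one candidate consists of the products whose inner product with $b$ is odd.

**Theorem 1.** *Algorithm 1 is a $1/2$-approximation for the one-way problem and a $1/4$-approximation for the two-way problem.*

*Proof.* Let $o^*$ be optimal. Candidate $L$ earns at least $\sum_{j\notin L}G^L_j(o_j^*)$. In the one-way problem, the empty set therefore earns at least the primary revenue of $o^*$, and the core set earns at least its add-on revenue. In the two-way problem, choose $b$ uniformly. Then $\mathbf P(j\notin L)=1/2$ and $\mathbf P(i\in L,\,j\notin L)=1/4$ for $i\neq j$. So the average candidate earns at least $\mathcal R^*/4$. ∎

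## 4. Hierarchies and Two-Way Discounts

This section proves the following two theorems from a common gadget. Customers are unweighted in both.

**Theorem 2.** *The tollbooth problem on trees with $N$ edges has*

1. *no $\varepsilon$-approximation for any $\varepsilon>0$, unless P = NP;*
2. *no $(\log N)^{-1+\varepsilon}$-approximation for any $\varepsilon>0$, unless NP has quasi-polynomial-time algorithms;*
3. *no $C(\log\log N)^3/\log N$-approximation for some constant $C$, unless ETH fails.*

**Theorem 3.** *For every $\varepsilon>0$, neither the two-way problem nor graph pricing has a $(1/4+\varepsilon)$-approximation, unless P = NP.*

### 4.1. The gadget

We start from Label Cover. An instance is a biregular bipartite graph $(U,W,E)$ with a map $\pi_e:\Sigma\to\Sigma'$ for each edge. An assignment $A$ gives each vertex of $U$ a symbol of $\Sigma$ and each vertex of $W$ a symbol of $\Sigma'$. It satisfies $e=(u,w)$ if $\pi_e(A(u))=A(w)$.

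We use the following consequence of the PCP theorem and parallel repetition (Arora et al. 1998, Raz 1998; see Feige 1998). For $0<\eta\le1/2$, a 3SAT formula with $n$ clauses can be transformed in time $n^{O(\log(1/\eta))}$ into an instance with alphabets of size $(1/\eta)^{O(1)}$. If the formula is satisfiable, some assignment satisfies every edge. Otherwise, no assignment satisfies more than an $\eta$ fraction of the edges.

The gadget consists of a finite set $\mathcal X$, labels $1,\dots,\Lambda$, and weights $\omega(x,x',\sigma)\ge0$. A *labeling* is a map $\chi:\mathcal X\to\{0,1,\dots,\Lambda\}$. Its *density* is the fraction of elements with a nonzero label. For $f:\mathcal X\to[0,1]$, define

$$\mathrm{val}(f,\chi)=\sum_{x}\ \sum_{x':\,\chi(x')\ne0}f(x)\,\omega(x,x',\chi(x')).$$

Think of $\chi(x')$ as the price level of $x'$, and of $f(x)$ as the probability that $x$ is cheap. Expectations of functions on $\mathcal X$ are uniform averages.

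**Lemma 1.** *Let $q\ge2$ and $d\ge1$ be integers. From a formula with $n$ clauses, one can construct in time $(nq)^{O(d\log q)}$ a gadget with $2\le\Lambda\le q^{O(d)}$ and $\omega(x,x,\sigma)=0$. Both $|\mathcal X|$ and a common denominator of the weights are at most $(nq)^{O(d\log q)}$. The gadget has three properties.*

*(a) For all $x$ and $\sigma$, we have $\sum_{x'}\omega(x,x',\sigma)\le 1/(q|\mathcal X|)$. In particular, the total weight is at most $\Lambda/q$.*

*(b) If the formula is satisfiable, some labeling $\chi$ of density $1-1/q$ has $\mathrm{val}(\mathbf 1_{\chi=0},\chi)=1-1/q$.*

*(c) If it is unsatisfiable, then for each labeling $\chi$ of density $g$ there is a function $m:\mathcal X\to[0,1]$ with $\mathbf E m=g$ and $\mathbf E|m-g|\le 1/(2\sqrt d)$ such that*

$$\mathrm{val}(f,\chi)\le\mathbf E[fm]+1/q\qquad\text{for every } f.$$

*Proof.* Take Label Cover with $\eta=q^{-3}$. Identify $\Sigma'$ with a set of binary vectors of length $a=\lceil\log_2|\Sigma'|\rceil$. For $s\in\mathbb Z_q^{a+1}$ and $\tau\in\Sigma'$, let $z_\tau=s_0+\sum_i\tau_is_i$. When $s$ is uniform, the $z_\tau$ are uniform and pairwise independent. This holds because each difference $z_\tau-z_{\tau'}$ has a coefficient $\pm1$ and does not involve $s_0$.

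An element of $\mathcal X$ is a tuple

$$x=(u_1,\dots,u_d,\,w,\,s,\,\kappa)\in U^d\times W\times\mathbb Z_q^{a+1}\times[q^2].$$

A label is a tuple $\sigma=(\sigma_1,\dots,\sigma_d,\sigma_*)\in\Sigma^d\times[q^2]$. We number the labels $1,\dots,\Lambda$.

Consider the following experiment. Draw $x$ uniformly. Draw a uniform edge $e=(u,w(x))$ at $w(x)$ and a uniform index $i\in[d]$. Then draw $x'$ uniformly subject to $u_i(x')=u$. By biregularity, $u$ and $x'$ are uniform. For $x\ne x'$, set

$$\omega(x,x',\sigma)=q\cdot\mathbf P\big[\text{the pair }(x,x')\text{ is drawn},\ \kappa(x')=\sigma_*,\ z_{\pi_e(\sigma_i)}(x)=0\big].$$

The size bounds are immediate. Part (a) holds because $\kappa(x')$ is uniform on $[q^2]$ and independent of $x$.

For (b), let $A$ satisfy every edge. Set $\chi(x)=0$ if $z_{A(w(x))}(x)=0$. Otherwise set $\chi(x)=(A(u_1(x)),\dots,A(u_d(x)),\kappa(x))$. This labeling has density $1-1/q$. Whenever $\chi(x)=0$ and $\chi(x')\ne0$, the conditions in the definition of $\omega$ hold. These two events are independent because $s(x')$ is drawn afresh. So the value is $q\cdot\frac1q\cdot(1-\frac1q)$.

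For (c), define

$$m_w(\tau)=\mathbf P\big[\chi(x')\ne0,\ \pi_e(\chi(x')_i)=\tau\ \big|\ w(x)=w\big],\qquad m(x)=\sum_\tau m_{w(x)}(\tau).$$

Then $0\le m\le1$ and $\mathbf E m=g$. Dropping the conditions $x\neq x'$ and $\kappa(x')=\sigma_*$ gives $\mathrm{val}(f,\chi)\le\mathbf E[fG]$, where

$$G(x)=q\sum_\tau m_{w(x)}(\tau)\,\mathbf 1\{z_\tau(x)=0\}.$$

Given $w(x)=w$, the variable $G$ has mean $m(x)$. By pairwise independence, its variance is at most $q\sum_\tau m_w(\tau)^2\le q\max_\tau m_w(\tau)$.

We claim that $\mathbf E_w\max_\tau m_w(\tau)\le\eta$. Assign to each $w$ a maximizing $\tau$. For each $u$, draw $i$ and $x'$ as in the experiment and assign $\chi(x')_i$, or any symbol if $\chi(x')=0$. The expected fraction of satisfied edges is at least $\mathbf E_w\max_\tau m_w(\tau)$, which proves the claim. Hence $\mathbf E|G-m|\le\sqrt{q\eta}=1/q$, and the bound on $\mathrm{val}$ follows.

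Finally, let $\gamma_i(u)=\mathbf P[\chi(x')\ne0\mid u_i(x')=u]$ for uniform $x'$. The functions $\gamma_i(u_i)-g$ are projections of $\mathbf 1_{\chi\neq0}-g$ onto mutually orthogonal subspaces. So $\sum_i\mathrm{Var}(\gamma_i)\le 1/4$. Since $m(x)=\mathbf E[\gamma_i(u)\mid w(x)]$, Jensen's inequality gives $\mathbf E|m-g|\le1/(2\sqrt d)$. ∎

The next lemma turns the gadget into a population of customers.

**Lemma 2.** *Fix $b_0>0$ and let $b_\sigma=b_0\Lambda^\sigma$. Suppose each $x'$ has a price $y(x')\ge0$ and each $x$ has a random price $Y_x\ge0$. For each $(x,x',\sigma)$, a mass $\omega(x,x',\sigma)/b_\sigma$ of customers pays $y(x')+Y_x$ if this sum is at most $b_\sigma$. Let $\chi(x')=\sigma$ if $b_{\sigma-1}<y(x')\le b_\sigma$, and let $\chi(x')=0$ if there is no such label. Let $f(x)=\mathbf P[Y_x\le b_\Lambda]$. Then the expected revenue is at most $\mathrm{val}(f,\chi)+3/q$.*

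*Proof.* When the customers $(x,x',\sigma)$ buy, they contribute $\omega(x,x',\sigma)$ times the sum of two ratios, $y(x')/b_\sigma$ and $Y_x/b_\sigma$. Each ratio is at most 1. We bound three kinds of terms.

- Ratios that are at most $1/\Lambda$ contribute at most $2/q$ in total, by Lemma 1(a).
- For each $x$ and each value of $Y_x$, at most one label $\sigma$ has $Y_x/b_\sigma\in(1/\Lambda,1]$. By Lemma 1(a), these terms contribute at most $1/q$.
- If the customers buy and $y(x')/b_\sigma>1/\Lambda$, then $\chi(x')=\sigma$ and $Y_x\le b_\Lambda$. These terms contribute at most $\mathrm{val}(f,\chi)$. ∎

### 4.2. The tollbooth instance

Fix a height $h\geq1$ and apply Lemma 1 with $q=2h$ and $d=1$. Take the complete tree of height $h$ in which each internal vertex $v$ has one child $v_x$ for each $x\in\mathcal X$. Leaves have height 0.

A vertex $v$ of height $s$ has weight $\mu(v)=|\mathcal X|^{s-h}$, so each level has total weight 1. Its budgets are

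$$b_\sigma(v)=\Lambda^{(h-s)\Lambda+\sigma},\qquad\sigma=0,\dots,\Lambda.$$

Thus budgets increase as we go down the tree.

For every internal vertex $v$, every $(x,x',\sigma)$, and every leaf in the subtree of $v_x$, create customers who want the path from $v_{x'}$ to that leaf. They have budget $b_\sigma(v)$ and mass

$$\frac{\omega(x,x',\sigma)}{b_\sigma(v)\,|\mathcal X|^{h-1}}.$$

We call these the customers of $v$. They form $\mu(v)$ times the population of Lemma 2. Here $y(x')$ is the price of the edge $vv_{x'}$, and $Y_x$ is the price of the path from $v$ to a uniform leaf in the subtree of $v_x$.

Charging at one level blocks the customers of all higher levels. A satisfying assignment tells the retailer which few subtrees to keep free. Without one, she must keep many paths free, and Lemma 4 shows that this is expensive.

**Lemma 3.** *If the formula is satisfiable, some pricing earns at least $h/2$.*

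*Proof.* Let $\chi$ be the labeling of Lemma 1(b), and call the root active. At an active internal vertex $v$, treat each $x$ as follows.

- If $\chi(x)=\sigma\ne0$, price the edge $vv_x$ at $b_\sigma(v)$ and make $v_x$ active.
- If $\chi(x)=0$, price this edge and the whole subtree of $v_x$ at zero.

The customers of an active vertex $v$ pay at least $\mu(v)(1-1/q)$. The active vertices at depth $k$ have total weight $(1-1/q)^k$. So the revenue is at least $h(1-1/q)^h\ge h/2$. ∎

**Lemma 4.** *If the formula is unsatisfiable, every pricing earns at most $3\ln(2h+1)+4$.*

*Proof.* Fix a pricing. At each internal vertex $v$, let $\chi_v$ be the labeling that Lemma 2 derives from the prices of the edges $vv_x$. Call the edge $vv_x$ *marked* if $\chi_v(x)\ne0$.

Let $\phi(v)$ be the fraction of leaves in the subtree of $v$ whose path to $v$ has no marked edge. For a leaf, $\phi=1$. Write $f_v(x)=\phi(v_x)$.

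Every marked edge inside the subtree of $v_x$ costs more than $b_\Lambda(v)$. Hence $\mathbf P[Y_x\le b_\Lambda(v)]\le f_v(x)$. Let $m_v$ be the function that Lemma 1(c) provides for $\chi_v$. By Lemmas 1 and 2, the customers of $v$ pay at most

$$\mu(v)\big(\mathbf E[f_vm_v]+4/q\big).$$

Define $Z=0$ at the leaves and $Z(v)=\mathbf E[f_vm_v]+\mathbf E_xZ(v_x)$ elsewhere. The total revenue is then at most $Z(\text{root})+4h/q=Z(\text{root})+2$.

Let $c_0=0$ and $c_s=c_{s-1}+e^{-c_{s-1}}$. With the convention $0\ln0=0$, put

$$\psi_c(\phi)=c(1-\phi)+\phi\ln(1/\phi).$$

We prove by induction that every vertex $v$ of height $s$ satisfies

$$Z(v)\le3\,\psi_{c_s}(\phi(v)).\tag{1}$$

For a leaf, both sides are zero. For an internal vertex, drop the subscript $v$, write $c=c_{s-1}$, and let $g$ be the density of $\chi$. Put $\tilde f=f\mathbf 1_{\chi=0}$, so that $\phi:=\phi(v)=\mathbf E\tilde f\le1-g$. By the induction hypothesis,

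$$Z(v)\le\mathbf E\big[fm+3\psi_c(f)\big].\tag{2}$$

*Marked children.* The concave function $r\mapsto r+\psi_c(r)$ is maximized at $r=e^{-c}$, where it equals $c+e^{-c}=c_s$. Since $m\le1$, the marked children contribute at most $3gc_s$ to (2).

*Unmarked children.* If $\phi=0$, they contribute $3c(1-g)$. Otherwise, let $D=\mathbf E[\tilde f\ln(\tilde f/\phi)]$. Their contribution equals

$$\mathbf E[\tilde fm]+3c(1-g-\phi)+3\phi\ln(1/\phi)-3D.$$

The function $\tilde f$ vanishes on a fraction $g$ of $\mathcal X$. So Jensen's inequality gives $D\ge\phi\ln\frac1{1-g}\ge\phi g$.

Now apply Young's inequality $ab\le a\ln a-a+e^b$ with $a=\tilde f/\phi$ and $b=m$. Since $e^m\le1+2m$ and $\mathbf Em=g$, we get

$$\mathbf E[\tilde fm]\le D+\phi(\mathbf Ee^m-1)\le D+2\phi g\le3D.$$

In both cases, the unmarked children contribute at most $3c(1-g-\phi)+3\phi\ln(1/\phi)$. Adding the marked children and using $c\le c_s$ and $1-g-\phi\ge0$ proves (1).

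Finally, $e^{c_s}\le e^{c_{s-1}}(1+2e^{-c_{s-1}})=e^{c_{s-1}}+2$, so $c_h\le\ln(2h+1)$. As $\psi_c\le c+1/e$, the revenue is at most $3\ln(2h+1)+3/e+2$. ∎

*Proof of Theorem 2.* Lemmas 3 and 4 give revenues that differ by a factor $\Omega(h/\log h)$. The tree satisfies

$$h\le\log_2N=O\big(h\log(2h)\log(nh)\big).$$

Since $\Lambda=h^{O(1)}$, the masses have a common denominator of size $N^{O(1)}2^{h^{O(1)}}$. Multiplying by it produces an unweighted instance in time $N^{O(1)}2^{h^{O(1)}}$.

For part 1, take $h$ to be a large constant. The reduction then takes polynomial time.

For part 2, assume $\varepsilon<1$ and take $h=\lceil(\log n)^{1/\varepsilon}\rceil$. The reduction takes quasi-polynomial time, and $\log N\le h^{1+\varepsilon+o(1)}$. So $(\log N)^{1-\varepsilon}=o(h/\log h)$.

For part 3, take $h=\lceil n^\gamma\rceil$ for a small constant $\gamma>0$. The reduction takes time $2^{o(n)}$, and $\log N/(\log\log N)^3=O(h/\log h)$.

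In each case, the stated approximation would decide satisfiability within the excluded time bound. ∎

### 4.3. Two-way discounts and graph pricing

*Proof of Theorem 3.* Apply Lemma 1 with a large constant $q$ and $d=q^2$. For an unsatisfiable formula and a labeling $\chi$ of density $g$, part (c) gives

$$\mathrm{val}(f,\chi)\le g\,\mathbf Ef+2/q.\tag{3}$$

*Two-way discounts.* The products are the elements of $\mathcal X$. Regular and discount prices lie in $\{0,\Lambda,\Lambda^2,\dots,\Lambda^\Lambda\}$, and $S$ is arbitrary. Let $\alpha_x(0)=1$ and $\alpha_x(p)=0$ for $p>0$. Set

$$\beta_{xx'}(p,e)=\sum_{\sigma:\,\Lambda^\sigma\ge e}\omega(x,x',\sigma)\Lambda^{-\sigma}.$$

This is a probability by Lemma 1(a), and it is nonincreasing in $e$.

If the formula is satisfiable, take $\chi$ from Lemma 1(b). Set $p_x=e_x=\Lambda^{\chi(x)}$ when $\chi(x)\neq0$, and $p_x=e_x=0$ otherwise. This earns at least $1-1/q$.

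Now suppose it is unsatisfiable, and consider any decision. Let $\chi(x)=\sigma$ if $e_x=\Lambda^\sigma$, and $\chi(x)=0$ if $e_x=0$. Only products with $p_x=0$ make primary sales, and these have $\chi(x)=0$. The terms of $\beta_{xx'}$ with $\Lambda^\sigma>e_{x'}$ add at most $1/q$ to the revenue. By (3), the revenue is at most

$$\mathrm{val}(\mathbf 1_{\chi=0},\chi)+1/q\le g(1-g)+3/q\le1/4+3/q.$$

*Graph pricing.* Alon et al. (2007) showed that there are acyclic digraphs in which every directed cut contains at most a $1/4+1/q$ fraction of the arcs. Fix one with arc set $\mathcal A$. Number its vertices so that every arc $(c,c')$ has $c>c'$.

The products are the pairs $(c,x)$ with $x\in\mathcal X$. Let $b_\sigma(c)=\Lambda^{c\Lambda+\sigma}$. For each arc $(c,c')$ and each $(x,x',\sigma)$, create customers who want $(c,x)$ and $(c',x')$. They have budget $b_\sigma(c')$ and mass $\omega(x,x',\sigma)/(|\mathcal A|\,b_\sigma(c'))$. Clearing denominators gives an unweighted instance of polynomial size.

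If the formula is satisfiable, price $(c,x)$ at $b_{\chi(x)}(c)$ when $\chi(x)\ne0$, and at zero otherwise. This earns at least $1-1/q$.

If it is unsatisfiable, let $\chi_c$ be the labeling that Lemma 2 derives from the prices in copy $c$, and let $g_c$ be its density. For an arc $(c,c')$, a price of $(c,x)$ that is at most $b_\Lambda(c')\le b_0(c)$ forces $\chi_c(x)=0$. By Lemma 2 and (3), the revenue is at most

$$\frac1{|\mathcal A|}\sum_{(c,c')\in\mathcal A}(1-g_c)\,g_{c'}+5/q.$$

The first term is the expected fraction of arcs in a random directed cut. So the revenue is at most $1/4+6/q$. Taking $q$ large completes both proofs. ∎

## 5. Space Constraints

We now return to one-way discounts. Here a price menu cannot encode a label, because the assortment problems only choose a subset. We need a different construction.

**Theorem 4.** *Under ETH, for every $\varepsilon>0$, none of the following problems has a $(1/2+\varepsilon)$-approximation:*

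1. *the one-way add-on problem, even with two options per product;*
2. *cardinality-constrained assortment planning under the Markov chain model;*
3. *cardinality-constrained assortment planning under customized MNL.*

*The last two statements hold even when only two distinct prices occur.*

In each problem, a customer type yields the larger of a safe revenue and a revenue from the selected offers. The selected offers help only if their revenue is concentrated on a few types. We show that it is hard to tell whether any selection is concentrated.

### 5.1. Offers and their views

We use the quasi-linear PCP theorem (Dinur 2007), the bounded-occurrence reduction of Papadimitriou and Yannakakis (1991), and the usual conflict graph of a formula. Together they give constants $\Delta$ and $0<\lambda<1/3$ with the following property.

A formula with $n_0$ clauses can be transformed in polynomial time into an integer $n$ with $n_0\le n\le n_0(\log n_0)^{O(1)}$ and a graph on a vertex set $V$. The graph has $|V|\le3n$ and maximum degree at most $\Delta$. If the formula is satisfiable, the graph has an independent set of size $n$. Otherwise, every independent set has size at most $(1-3\lambda)n$.

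Assume $n$ is large, and set

$$\ell=\lceil n^{0.9}\rceil,\qquad r=\lceil n^{0.3}\rceil,\qquad\delta=2^{-\lceil n^{0.05}\rceil},\qquad k=\lceil n^\ell/2\rceil.$$

An *offer* is a tuple $x\in V^\ell$ in which no two entries are adjacent and no vertex occurs more than ten times. Let $\mathcal T$ be the set of offers. A *view* of $x$ is obtained by reading $r$ independent uniform positions of $x$. Its law on $V^r$ is denoted by $P_x$.

**Lemma 5.** *Suppose the formula is unsatisfiable, and let $B\subseteq V^r$ satisfy $|B|\le4n^r/\delta^3$. Then at most $\delta k$ offers have $P_x(B)\ge\delta$.*

*Proof.* Let $\mathcal F$ be the set of these offers, and assume it is nonempty. Let $X$ be uniform on $\mathcal F$. The set $\mathcal F$ is closed under permuting positions, so $X$ is exchangeable. Hence the conditional entropies $H_t=H(X_{t+1}\mid X_1,\dots,X_t)$ are nonincreasing in $t$. We use natural logarithms and write $U=(X_1,\dots,X_r)$.

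*Step 1: $U$ has low entropy.* Let $D(v)$ be the Hamming distance from $v$ to $B$. For $x\in\mathcal F$, the measure $P_x$ is a product measure, so McDiarmid's inequality gives

$$\delta\le P_x(D=0)\le\exp\big(-2(\mathbf E_{P_x}D)^2/r\big).$$

Thus $\mathbf E_{P_x}D=O(n^{0.175})$. The $r$ sampled positions are distinct with probability at least $1/2$. Given this event, a view of $X$ has the law of $U$. So $\mathbf ED(U)=O(n^{0.175})$.

We can describe $U$ by $D(U)$, a nearest point of $B$, and $D(U)$ corrections. This gives

$$H(U)\le\ln(r+1)+\ln|B|+\mathbf ED(U)\ln(3nr)\le r(\ln n+\eta),$$

where $\eta=O(n^{-0.125}\ln n)$. In particular, $H_r\le\ln n+\eta$.

*Step 2: a distribution of high entropy has conflicts.* For a distribution $\nu$ on $V$, let $Q(\nu)$ be the probability that two independent draws are adjacent. We claim that

$$H(\nu)\ge\ln n-\lambda\quad\Longrightarrow\quad Q(\nu)=\Omega(1/n).\tag{4}$$

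Choose a constant $\theta\in(0,1)$ with $3\theta+3\theta\ln(1/\theta)<\lambda$. Let $V'=\{a:\nu(a)\ge\theta/n\}$, so that $\nu(V\setminus V')\le3\theta$. Compare $\nu$ with the distribution proportional to 1 on $V'$ and to $\theta$ elsewhere. Gibbs' inequality gives

$$H(\nu)\le\ln(|V'|+3\theta n)+3\theta\ln(1/\theta).$$

The hypothesis of (4) therefore forces $|V'|>(1-2\lambda)n$. The set $V'$ must span at least $\lambda n$ edges. Otherwise, deleting one endpoint of each edge would leave an independent set larger than $(1-3\lambda)n$. Hence $Q(\nu)\ge\lambda\theta^2/n$.

*Step 3: conflicts reduce later entropies.* Let $t=\lfloor\ell/2\rfloor$, $W=(X_{r+1},\dots,X_{r+t})$ and $Y=X_{r+t+1}$. Given $U$, every later coordinate has the same law, which we call $\nu_U$. Let $\Gamma(W)$ be the set of neighbors of entries of $W$. Since $Y\notin\Gamma(W)$,

$$H_r-H_{r+t}=I(Y;W\mid U)\ge\mathbf E\big[-\ln(1-\nu_U(\Gamma(W)))\big]\ge\mathbf E\,\nu_U(\Gamma(W)).$$

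Each vertex is adjacent to at most $10\Delta$ entries of $W$. Therefore

$$H_r-H_{r+t}\ge\frac t{10\Delta}\,\mathbf EQ(\nu_U).\tag{5}$$

Suppose that $H_r=\mathbf EH(\nu_U)>\ln n-\lambda/2$. Since $H(\nu_U)\le\ln(3n)$, the hypothesis of (4) holds for $\nu_U$ with probability at least $\lambda/3$. Then (4), (5) and Step 1 give

$$H_{r+t}\le\ln n+\eta-\Omega(t/n)=\ln n-\Omega(n^{-0.1}).$$

If instead $H_r\le\ln n-\lambda/2$, the same bound holds because $H_{r+t}\le H_r$.

*Step 4: counting.* By the chain rule,

$$\ln|\mathcal F|\le(r+t)(\ln n+\eta)+(\ell-r-t)\big(\ln n-\Omega(n^{-0.1})\big)=\ell\ln n-\Omega(n^{0.8}),$$

because $\ell\eta=o(n^{0.8})$. Hence $|\mathcal F|\le\delta k$. ∎

### 5.2. Customer types

Let $R$ be the power of two with $n^r/\delta\le R<2n^r/\delta$. Encode the views as distinct binary strings of length $O(r\log n)$. Let $\Phi$ be the set of all linear maps over $\mathbb F_2$ from these strings to $\mathbb F_2^{\log_2R}$.

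A *type* is a pair $j=(\varphi,y)$, where $\varphi\in\Phi$ and $y\in\mathbb F_2^{\log_2R}$. The number of types is $J=|\Phi|R=2^{O(r^2\log^2n)}\le\delta k$. For an offer $x$ and a set $A\subseteq\mathcal T$, define

$$a_{jx}=\frac{P_x(\varphi^{-1}(y))}{k|\Phi|},\qquad a_j(A)=\sum_{x\in A}a_{jx},\qquad F(A)=\sum_j\max\{1/J,\ a_j(A)\}.$$

Note that $\sum_ja_j(A)=|A|/k$.

**Lemma 6.** *If the formula is satisfiable, some $A$ with $|A|=k$ has $F(A)\ge2-\delta$. Otherwise, $F(A)\le1+6\delta$ whenever $|A|\le(1+\delta)k$.*

*Proof.* Let $I$ be an independent set of size $n$. A uniform tuple in $I^\ell$ repeats some vertex eleven times with probability at most $\binom\ell{11}n^{-10}=o(1)$. So we can choose $A\subseteq\mathcal T\cap I^\ell$ with $|A|=k$. Then $a_j(A)>0$ only if $y\in\varphi(I^r)$, which holds for at most a $\delta$ fraction of the types. Hence $F(A)\ge1+(1-\delta)$.

Now let the formula be unsatisfiable. The measure $P=\frac1k\sum_{x\in A}P_x$ has mass at most $1+\delta\le2$. Let $B=\{v:P(v)>\delta^2/R\}$, so that $|B|\le4n^r/\delta^3$. Lemma 5 gives

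$$P(B)\le(\delta k+\delta|A|)/k\le3\delta.$$

Let $P'$ be the restriction of $P$ to the complement of $B$, and let $M\le1+\delta$ be its mass. Then $\sum_vP'(v)^2\le2\delta^2/R$. Two distinct views collide under a uniform $\varphi$ with probability $1/R$. Therefore

$$\mathbf E_\varphi\sum_y\big(P'(\varphi^{-1}(y))-M/R\big)^2\le2\delta^2/R.$$

By Cauchy–Schwarz, $\mathbf E_\varphi\sum_y|P'(\varphi^{-1}(y))-M/R|\le2\delta$. It follows that

$$F(A)=\mathbf E_\varphi\sum_y\max\{1/R,\ P(\varphi^{-1}(y))\}\le\max\{1,M\}+2\delta+3\delta\le1+6\delta.\qquad∎$$

### 5.3. The three reductions

*Proof of Theorem 4.* Let $\tau=|\mathcal T|$. If $\tau<k$, the formula is unsatisfiable, so assume $\tau\ge k$.

*One-way discounts.* Create a core product for each type $j$. It has demand 1 at price 0 and demand $\delta$ at price $1/(\delta J)$. Create a supportive product for each offer $x$, with regular price 2, discount price 1, and no primary demand. Let $\beta_{jx}(2,2)=0$, $\beta_{jx}(2,1)=a_{jx}$, and $S=k$.

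If the set $A$ is discounted, the best core prices earn

$$\sum_j\max\{a_j(A),\ 1/J+\delta a_j(A)\}\in[F(A),\,F(A)+\delta].$$

*Markov chain.* Create a product of price 1 for each type and a product of price $J\tau$ for each offer. A customer starts at a uniform type $j$. From there she moves to offer $x$ with probability $a_{jx}/\tau$ and otherwise leaves. From an offer she always leaves. Let $S=k+J$.

If $A$ is the set of carried offers, type $j$ contributes $1/J$ when it is carried and $a_j(A)$ when it is not. So the revenue is at most $F(A)$. When $|A|=k$, there is room to carry any set of types, and $F(A)$ is attained.

*Customized MNL.* The types are equally likely. One product has price 1 and weight $1/\delta$ for every type. Each offer $x$ has price $J\tau/\delta$ and weight $\delta a_{jx}/\tau$ for type $j$. Let $S=k+1$, and let $A$ be the set of carried offers.

Any display earns at most $(w+Ja_j(A))/(1+w)$ from type $j$, where $w\in\{0,1/\delta\}$. This is at most $\max\{1,Ja_j(A)\}$, so the revenue is at most $F(A)$. Showing only the cheap product earns $1/(1+\delta)$. Showing only $A$ earns at least $Ja_j(A)/(1+\delta)$, because the offers have total weight at most $\delta$. So carrying $A$ and the cheap product earns at least $F(A)/(1+\delta)$.

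In all three problems, Lemma 6 shows that the optimum is at least $2-3\delta$ for a satisfiable formula and at most $1+7\delta$ otherwise. The instances are built in time $2^{O(n^{0.9}\log n)}=2^{o(n_0)}$, and $\delta\to0$. A $(1/2+\varepsilon)$-approximation would therefore refute ETH. ∎

## 6. Learning Algorithm and Regret Analysis

Suppose that $\alpha$ and $\beta$ are unknown. In each of $T$ periods, the retailer chooses a decision $o_t$ and observes each buyer's purchases. Given the decisions, the periods are independent. Let $K$ bound the number of options per product, and let $\hat p$ be the largest price. Define

$$\mathrm{Regret}_\rho(T)=\rho\,T\,\mathcal R^*-\mathbf E\sum_{t=1}^T\mathcal R(o_t).$$

**Algorithm 2.** Let $\xi=\ln(2N^2KT^2)$. Estimate a parameter that has been observed $c$ times by its empirical mean plus $\sqrt{\xi/c}$, capped at 1. Use the estimate 1 if $c=0$. In each period, run Algorithm 1 on the estimates.

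**Theorem 5.** *Let $\rho=1/2$ for the one-way problem and $\rho=1/4$ for the two-way problem.*

1. *Algorithm 2 has $\mathrm{Regret}_\rho(T)=O(N^2\hat p\sqrt{KT\xi})$.*
2. *For constants $\varepsilon,\gamma>0$, no polynomial-time learner guarantees $\mathrm{Regret}_{\rho+\varepsilon}(T)\le\hat p\,(NK)^{O(1)}T^{1-\gamma}$. This assumes the randomized version of ETH for the one-way problem, and NP $\not\subseteq$ BPP for the two-way problem.*

*Proof.* Part 1 follows the triggering argument of Wang and Chen (2017). By Hoeffding's inequality, with probability at least $1-1/T$, every estimate exceeds its parameter by an amount in $[0,\,2\sqrt{\xi/\max\{c,1\}}\,]$. Mark estimated quantities with a tilde. On this event, monotonicity and Theorem 1 give

$$\rho\mathcal R^*-\mathcal R(o_t)\le\tilde{\mathcal R}(o_t)-\mathcal R(o_t)\le N\hat p\sum_i(\tilde\alpha_i-\alpha_i)+\hat p\sum_{i\ne j}\alpha_i(\tilde\beta_{ij}-\beta_{ij}).$$

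The relevant counter of $\alpha_i$ increases in every period. That of $\beta_{ij}$ increases with conditional probability $\alpha_i$. For each $i$ and each pair $(i,j)$, the sum of $1/\sqrt{\max\{c,1\}}$ over all increments is at most $3\sqrt{KT}$. Summing these bounds proves part 1, since the failure event costs at most $N^2\hat p$.

For part 2, simulate the learner on the instances of Theorems 3 and 4, chosen so that their revenue ratio is below $\rho+\varepsilon/3$. These instances have $\hat p=O(1)$, and $\mathcal R^*\ge1/2$ for a satisfiable formula. In that case, for a polynomially large $T$, the average of $\mathcal R(o_t)/\mathcal R^*$ has expectation at least $\rho+2\varepsilon/3$. So it exceeds $\rho+\varepsilon/3$ with probability at least $\varepsilon/3$. Evaluating $\mathcal R(o_t)$ for every decision then certifies satisfiability, and repetition reduces the error probability. ∎

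## 7. Discussion

### 7.1. Assumptions on demand

The hard instances use steep demand curves or widely separated prices. Our theorems do not rule out better ratios for smooth demand or a narrow price range. They show that any such improvement must use an assumption of this kind. In particular, the FPTAS of Simchi-Levi et al. (2020) cannot survive core-dependent add-on demand, even without substitution.

### 7.2. Assumptions on complexity and size

Theorem 2(1) and Theorem 3 assume only P ≠ NP. Theorem 4 uses ETH because its instances have subexponential size, and we do not prove NP-hardness at the threshold $1/2$.

The ratios in Theorem 2 are stated in terms of the number of products, as is the guarantee of Gamzu and Segev (2010). In parts 2 and 3, the number of customers is quasi-polynomial in $N$.

## 8. Conclusions and Future Research Directions

The tractability of add-on pricing depends sharply on how products are linked. Under standard complexity assumptions, the best ratio is $1/2$ for one-way links and $1/4$ for two-way links. For hierarchies it is $1/\log N$ up to powers of $\log\log N$. In the two discount models, a simple loss-leader rule already has the best possible worst-case guarantee.

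Three questions remain. The first is to close the $(\log\log N)^2$ gap for the tollbooth problem. The second is whether Theorem 4 holds assuming only P ≠ NP. The third is to find the best ratios for demand families used in practice, such as linear and log-concave demand.

## References

Aaronson S, Impagliazzo R, Moshkovitz D (2014) AM with multiple Merlins. *Proc. CCC*.

Ahlswede R, Gács P, Körner J (1976) Bounds on conditional probabilities with applications in multi-user communication. *Z. Wahrsch. Verw. Gebiete* 34.

Alon N, Bollobás B, Gyárfás A, Lehel J, Scott A (2007) Maximum directed cuts in acyclic digraphs. *J. Graph Theory* 55.

Arora S, Lund C, Motwani R, Sudan M, Szegedy M (1998) Proof verification and the hardness of approximation problems. *J. ACM* 45.

Balcan M-F, Blum A (2007) Approximation algorithms and online mechanisms for item pricing. *Theory of Computing* 3.

Blanchet J, Gallego G, Goyal V (2016) A Markov chain approximation to choice modeling. *Oper. Res.* 64.

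Braverman M, Ko YK, Rubinstein A, Weinstein O (2017) ETH hardness for densest-$k$-subgraph with perfect completeness. *Proc. SODA*.

Désir A, Goyal V, Segev D, Ye C (2020) Constrained assortment optimization under the Markov chain–based choice model. *Management Sci.* 66.

Dinur I (2007) The PCP theorem by gap amplification. *J. ACM* 54.

El Housni O, Topaloglu H (2023) Joint assortment optimization and customization under a mixture of multinomial logit models: Value of personalized assortments. *Oper. Res.* 71.

Elbassioni K, Raman R, Ray S, Sitters R (2009) On profit-maximizing pricing for the highway and tollbooth problems. *Proc. SAGT*.

Feige U (1998) A threshold of $\ln n$ for approximating set cover. *J. ACM* 45.

Gamzu I, Segev D (2010) A sublogarithmic approximation for highway and tollbooth pricing. *Proc. ICALP*.

Grandoni F, Rothvoß T (2016) Pricing on paths: A PTAS for the highway problem. *SIAM J. Comput.* 45.

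Guruswami V, Hartline J, Karlin A, Kempe D, Kenyon C, McSherry F (2005) On profit-maximizing envy-free pricing. *Proc. SODA*.

Hu T, Ghuge R (2026) Near-optimal regret bounds for monotone stochastic optimization under semi-bandit feedback. arXiv:2610.17320.

Impagliazzo R, Levin L, Luby M (1989) Pseudo-random generation from one-way functions. *Proc. STOC*.

Impagliazzo R, Paturi R, Zane F (2001) Which problems have strongly exponential complexity? *J. Comput. System Sci.* 63.

Khandekar R, Kimbrel T, Makarychev K, Sviridenko M (2009) On hardness of pricing items for single-minded bidders. *Proc. APPROX*.

Lee E (2015) Hardness of graph pricing through generalized Max-Dicut. *Proc. STOC*.

Manurangsi P (2017) Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. *Proc. STOC*.

Papadimitriou C, Yannakakis M (1991) Optimization, approximation, and complexity classes. *J. Comput. System Sci.* 43.

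Raz R (1998) A parallel repetition theorem. *SIAM J. Comput.* 27.

Simchi-Levi D, Sun R, Zhang H (2020) Online learning and optimization for revenue management problems with add-on discounts. arXiv:2005.00947.

Udwani R (2025) Submodular order functions and assortment optimization. *Management Sci.* 71.

Wang H, Li X, Talluri K (2022) Learning to sell a focal-ancillary combination. arXiv:2207.11545.

Wang Q, Chen W (2017) Improving regret bounds for combinatorial semi-bandits with probabilistically triggered arms and its applications. *Proc. NeurIPS*.
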